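\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}

\title{Complete Asymptotics of Ricci Flow Neckpinches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{center}
\large Abstract
\end{center}

We expand an arbitrary neckpinch of a closed Ricci flow to all orders, with no symmetry or Type-I assumption. Either the expansion is universal up to scaling, or it is exponential and is determined by a power series $W$ and a sequence of non-symmetric modes. We then decide exactly which finite parts of these data occur in Type-I flows: the only restriction is that the first nonzero term of $W$ be even and positive. When $W$ has such a term, the expansion holds on a fixed neighborhood of the neck up to the singular time. This sharpens a theorem of Mahmoudian on the leading term in the symmetric case. It also yields Type-I neckpinches of every even order, and others whose leading term is not rotationally symmetric.

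\section{Introduction}

Consider a Ricci flow $\partial_t g=-2\Ric(g)$, defined for $t<T$ on a closed connected manifold $M^{n+1}$ with $n\ge2$. We write
$$\vt=T-t,\qquad \tau=-\log\vt,\qquad \tilde g(\tau)=g(t)/\vt .$$
Let $g_S=2(n-1)g_{can}$, and let $\bar g=d\sigma^2+g_S$ be the cylinder metric on $\mathbb R\times\mathbb S^n$. The flow has a \emph{neckpinch} at $p\in M$ if $(M,\tilde g(\tau),p)$ converges to this cylinder in the smooth pointed sense as $\tau\to\infty$.

Angenent and Knopf \cite{AK04,AK07} constructed rotationally symmetric neckpinches on $\mathbb S^{n+1}$ whose rescaled radius satisfies
\begin{equation}\label{old1}
u=1+\frac{\sigma^2-2}{8\tau}+o(1/\tau).
\end{equation}
These flows are Type-I, meaning that $\vt|\Rm|$ is bounded. Angenent, Isenberg and Knopf \cite{AIK} constructed Type-II examples with
\begin{equation}\label{old2}
u=1+Ce^{(1-m/2)\tau}H_m(\sigma)+o(e^{(1-m/2)\tau}),\qquad m\ge3,
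\end{equation}
and $C<0$. Here $H_m=e^{-\partial_\sigma^2}\sigma^m$ is the monic Hermite polynomial. Mahmoudian \cite[Theorem 2.1]{Mah} proved that a Type-I neckpinch at the equator of a rotation and reflection symmetric sphere either satisfies \eqref{old1} or \eqref{old2} on compact sets, or converges faster than every exponential. His theorem does not say which pairs $(m,C)$ occur, what follows the first term, or what happens without symmetry. We address these three questions.

Without symmetry, uniqueness of cylindrical blow-ups was proved by Colding and Minicozzi \cite{CM} for Type-I flows. Fang and Li \cite{FL} obtained convergence in a fixed gauge at the rate $\tau^{-1+\eps}$. The closest work in this generality is that of Bamler and Lai \cite{BL}. They reduce a nearly cylindrical flow to differential inequalities for finitely many modes, and deduce higher order asymptotics of ancient flows. Our Theorem \ref{main} is a counterpart at a finite singular time, proved by a different iteration. Theorems \ref{outer} and \ref{exist} require control of the flow outside the parabolic region and up to time $T$.

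On the side of existence, flat blow-up profiles for the semilinear heat equation go back to \cite{HV,BK}, and degenerate neckpinches in mean curvature flow to \cite{AV}. Stolarski \cite{Sto} realized asymptotically conical shrinkers by closed Ricci flows. Choi and Lai \cite{CL} prescribed the rate of convergence to a compact shrinker. Chen, Lee, Sun and Zhao \cite{CLSZ} prescribed certain first order asymptotics for closed mean curvature flows. We know of no earlier Type-I Ricci flow satisfying \eqref{old2} with $C\ne0$.

\section{Main Results and Outline of The Proof}

\subsection{Statement of The Main Theorems}

The linearization of the rescaled flow at $\bar g$, in DeTurck's gauge, is
$$L=\Delta-\tfrac\sigma2\partial_\sigma+2\Rm .$$
Its spectrum in $L^2(e^{-\sigma^2/4})$ lies in $\Sigma=\frac1{2(n-1)}\mathbb Z$. For $\lambda\ge0$, Lemma \ref{spec} gives a splitting
\begin{equation}\label{split}
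\ker(L+\lambda)=G_\lambda\oplus\mathbb R\,H_{2\lambda+2}\,g_S\oplus N_\lambda .
\end{equation}
The space $G_\lambda$ consists of Lie derivatives of $\bar g$. The middle summand is absent unless $2\lambda$ is an integer. The elements of $N_\lambda$ have zero average under $O(n+1)$, and we call them \emph{non-symmetric modes}.

By \emph{data} we mean a formal power series $W=\sum_{m\ge3}c_mx^m$ and a sequence $v=(v_\lambda)_{\lambda>0}$ with $v_\lambda\in N_\lambda$. The entries $c_{2\lambda+2}$ and $v_\lambda$ are said to have \emph{order} $\lambda$. In Section \ref{models} an explicit recursion attaches two objects to the data. The first is a sequence of approximate solutions $g^{[N]}(t)$, which are corrections of
$$dx^2+(\vt+W(x))\,g_S .$$
The second is their expansion $\bar g+\sum_{0<\lambda\in\Sigma}e^{-\lambda\tau}h_\lambda$ in the variable $\sigma=x/\sqrt\vt$. Each $h_\lambda$ is polynomial in $\sigma$ and $\tau$, and
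\begin{equation}\label{triang}
h_\lambda=c_{2\lambda+2}H_{2\lambda+2}\,g_S+v_\lambda+(\text{terms determined by data of lower order}).
\end{equation}

\begin{thm}\label{main}
Let $g(t)$ be any closed Ricci flow with a neckpinch at $p$. Then exactly one of the following holds. In both cases $\phi_\tau$ denotes embeddings of the indicated part of the cylinder with $\sigma(\phi_\tau^{-1}(p))\to0$, and the estimates hold with all spatial derivatives.
\begin{enumerate}
\item There is a constant $C$ such that, for every $J\ge4$ and suitable $\phi_\tau$,
$$\phi_\tau^*\tilde g(\tau)=d\sigma^2+\exp\Big(2\sum_{j=1}^J\alpha^jU_j(\sigma)\Big)g_S+O(\tau^{2-J})\qquad\text{on }|\sigma|\le\log\tau .$$
Here $\alpha$ is the solution of $\alpha'=\sum_{j=2}^Jb_j\alpha^j$ with
\begin{equation}\label{alpha}
\alpha=\frac1{8\tau}+\frac{(5-n)\log\tau}{16\tau^2}+\frac C{\tau^2}+o(\tau^{-2}).
\end{equation}
The polynomials $U_1=H_2$, $U_2=8-H_4,\dots$ and the numbers $b_2=-8$, $b_3=32(5-n),\dots$ depend only on $n$.
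\item The flow has data $(W,v)$ in the sense of Definition \ref{hasdata}, unique up to the action of $O(n+1)\times\mathbb Z_2$. In particular, for every $\Lambda$ and suitable $\phi_\tau$,
$$\phi_\tau^*\tilde g(\tau)=\bar g+\sum_{\lambda\le\Lambda}e^{-\lambda\tau}h_\lambda+o(e^{-\Lambda\tau})\qquad\text{on }|\sigma|\le\tau .$$
\end{enumerate}
\end{thm}

The series $W$ governs the flow far outside the parabolic region.

\begin{thm}\label{outer}
In case 2, suppose that $W\neq0$, and let $c_mx^m$ be its first nonzero term.
\begin{enumerate}
\item If $m$ is odd or $c_m<0$, the flow is not Type-I.
\item If $m$ is even and $c_m>0$, then for every $N$ there are $N'$, $\delta>0$ and embeddings $\phi_t$ of $[-\delta,\delta]\times\mathbb S^n$ onto neighborhoods of $p$ such that
$$|\phi_t^*g(t)-g^{[N']}(t)|_{g^{[N']}(t)}\le(x^2+\vt)^{N/2}$$
for all $|x|\le\delta$ and all $t<T$ close to $T$.
\end{enumerate}
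\end{thm}

The sign condition is the only obstruction at any finite order.

\begin{thm}\label{exist}
Fix a closed connected manifold $M^{n+1}$, a number $\Lambda$, and data $(W,v)$ of order at most $\Lambda$. These are the data, through order $\Lambda$, of a neckpinch of some Type-I Ricci flow on $M$ if and only if $W=0$ or the first nonzero term of $W$ has even degree and positive coefficient.

If this holds, $M=\mathbb S^{n+1}$ and $v=0$, the flow can be chosen rotationally symmetric. It can also be chosen reflection symmetric when $W$ is even.
\end{thm}

In the setting of \cite{Mah}, write $g=ds^2+\psi^2g_{can}$, where $s$ is arclength from the equator. Put $u=\psi/\sqrt{2(n-1)\vt}$ and $\sigma=s/\sqrt\vt$.

\begin{cor}\label{sym}
Let a rotation and reflection symmetric Type-I flow on $\mathbb S^{n+1}$ have a neckpinch at the equator. Then, to all orders, either $\log u\sim\sum\alpha^jU_j$ with $\alpha$ as in \eqref{alpha}, or $u\sim1+\sum_{j\ge1}e^{-j\tau/2}u_j(\sigma,\tau)$ with polynomials $u_j$.

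The asymptotics \eqref{old2} with $C\ne0$ occur for such a flow if and only if $m$ is even and $C>0$. In that case $\psi(s,T)^2$ has a complete expansion in powers of $|s|$ and $\log|s|$, beginning with $4(n-1)Cs^m$.
\end{cor}

\subsection{Remarks About The Statements}

Parabolic rescaling translates $\tau$, and so changes $C$ in \eqref{alpha} arbitrarily. Hence all neckpinches in case 1 agree to all orders after scaling, and every $C$ is attained by rescaling an example of \cite{AK07}.

The list of leading terms in \cite{Mah} is incomplete once symmetry is dropped. Let $\theta$ be a first spherical harmonic and $\lambda=\frac n{2(n-1)}$. Apply Theorem \ref{exist} with $W=x^6$, taking for $v_\lambda$ the $N_\lambda$-component of $\theta\,d\sigma^2$. We obtain a Type-I flow whose rescaled scalar curvature is $\frac n2+\lambda e^{-\lambda\tau}\theta+o(e^{-\lambda\tau})$. On $\mathbb S^4$, for example, the rate is $e^{-3\tau/4}$.

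Our existence theorem concerns finite orders and Type-I flows. We do not determine which infinite sequences of data occur. In particular we do not discuss the zero sequence, which corresponds to the super-exponential alternative of \cite{Mah}.

\subsection{Outline of The Proof}

We improve the coordinates and the approximate solution together, one order at a time. The following notation covers all the rates that we need.

A \emph{clock} is a function $\kappa(\tau)\to\infty$ with Lipschitz constant at most $1$. For $\beta>0$, a time dependent tensor $k$ is $O_\beta$ if there is $c>0$ such that, for all $j$ and all $\eps>0$,
$$|\nabla^jk|\le C_{j,\eps}\,e^{-(\beta-\eps)\kappa}\qquad\text{on }|\sigma|\le c\kappa^2\text{ for large }\tau .$$
Polynomial factors in $\sigma$ and $\kappa$ do not affect this property. We allow $c$ to decrease finitely many times in each argument.

A \emph{gauge} is a family of embeddings $\phi_\tau:\{|\sigma|\le c\kappa^2\}\to M$, smooth in space and $C^1$ in time, with $\sigma(\phi_\tau^{-1}(p))\to0$. Its metric $g_\phi=\phi_\tau^*\tilde g$ and its velocity $Z_\phi=d\phi_\tau^{-1}(\partial_\tau\phi_\tau)$ satisfy $\F(g_\phi,Z_\phi)=0$, where
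$$\F(g,Z)=\partial_\tau g-g+2\Ric(g)-\Lie_Zg .$$
The shrinking cylinder corresponds to $(\bar g,Z_0)$ with $Z_0=-\frac\sigma2\partial_\sigma$.

Section \ref{apriori} produces a first gauge, and Section \ref{linear} supplies the linear theory used to improve it. Section \ref{neutral} shows that case 1 holds unless the convergence is exponential. Section \ref{exp} constructs $g^{[N]}$ and finishes the proofs of Theorems \ref{main} and \ref{outer}. Section \ref{construction} perturbs $g^{[N]}$ to an exact flow. The key point in the last two sections is that $g^{[N]}$ is accurate to arbitrarily high order up to time $T$. We can therefore afford stability estimates which lose a fixed power of the scale.

We use Shi's derivative estimates and interior parabolic estimates freely. We also use pseudolocality in the following form \cite[10.3]{Per}, \cite{Lu}. If at some time a ball of radius $\ell$ in a closed flow has $|\Rm|\le\ell^{-2}$ and volume at least $c\ell^{n+1}$, then $|\Rm|\le(\eta\ell)^{-2}$ on the concentric ball of radius $\eta\ell$ for a further time $(\eta\ell)^2$, as long as the flow exists. Here $\eta=\eta(n,c)>0$.

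\section{Apriori Estimates}\label{apriori}

We need one barrier in two settings. On $M$, let $\Box=\partial_\tau-\Delta_{\tilde g}$ and let $\varrho$ be the $\tilde g$-distance to $p$. On the cylinder, let $\Box=\partial_\tau-\Delta+\frac\sigma2\partial_\sigma$ and $\varrho=|\sigma|$.

\begin{lem}\label{barrier}
Given $C_0,\beta,c>0$, let $\nu$ and then $R_0$ be large in terms of $n,C_0,\beta$. Once $\tau$ and $\kappa$ are large, the function
$$\Psi=e^{-\beta\kappa}\varrho^\nu+e^{\varrho-c\kappa^2}$$
satisfies $\Box\Psi\ge C_0\Psi+e^{-\beta\kappa}\varrho^\nu$ for $\varrho\ge R_0$. So does its first summand.
\end{lem}

\begin{proof}
For $\varrho\ge1$ we have $\Box\varrho\ge\varrho/2-C(n)$. On $M$ this holds in the barrier sense by \cite[Lemma 8.3(a)]{Per}, which needs a curvature bound only near $p$. Hence $\Box$ multiplies the first summand by at least
$$\nu/2-\beta-C\nu/\varrho-\nu^2/\varrho^2\ge C_0+2 .$$
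It multiplies the second summand by at least $\varrho/2-C-2c\kappa$. This exceeds $C_0$ unless $\varrho\le C'\kappa$, and there the second summand is smaller than every power of $e^{-\kappa}$.
\end{proof}

Wherever the curvature of $\tilde g$ is close to that of $\bar g$, we have $\Box|\nabla\Rm|\le C_0|\nabla\Rm|$ with $C_0=C_0(n)$. Fix $\nu$ and $R_0$ for this $C_0$ and all $\beta\le1$. Let $\mathcal O$ be the orbit of the cylinder's curvature tensor under the orthogonal group, and put
$$\omega(\tau)=\sup_{\varrho\le R_0}\big(|\nabla\Rm_{\tilde g}|+\operatorname{dist}(\Rm_{\tilde g},\mathcal O)\big).$$
By hypothesis $\omega\to0$.

\begin{prop}\label{first}
If $\omega\le Ce^{-\gamma\kappa}$ for a clock $\kappa$ and some $\gamma\in(0,1]$, there is a gauge with $(g_\phi,Z_\phi)=(\bar g,Z_0)+O_\gamma$.
\end{prop}

\begin{proof}
\emph{Curvature.} Call a point $\eps$-cylindrical if $\tilde g$, based at that point, is $\eps$-close to $\bar g$ in the pointed $C^{[1/\eps]}$ sense. Given $\eps'>0$, if $\eps$ is small then the flow around an $\eps$-cylindrical point stays $\eps'$-close to the shrinking cylinder for one unit of $\tau$. Indeed, by pseudolocality a sequence of such flows with $\eps\to0$ subconverges for a definite time to a complete flow of bounded curvature. The limit is the shrinking cylinder by uniqueness \cite{CZ}, and we repeat this finitely often. Fix a small $\eps'$ and the corresponding $\eps$.

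Put $\hat\kappa=\min\{\kappa,K+\tau-\tau_0\}$, where $K$ is large and $\tau_0$ is large in terms of $K$. For $\tau\ge\tau_0$ we have $\hat\kappa\ge K$, and $\kappa-\hat\kappa$ is bounded. By the convergence at $p$, we may assume that for $\tau\in[\tau_0,\tau_0+1]$ all points with $\varrho\le10K^2$ are $\eps$-cylindrical and have $|\nabla\Rm|\le e^{-K}$.

We claim that all points with $\varrho\le2\hat\kappa^2$ are $\eps$-cylindrical for all $\tau\ge\tau_0$. Suppose this holds up to time $\tau_1$. In one unit of time, axial distances grow by a factor close to $e^{1/2}>3/2$. So up to time $\tau_1+1$ the region $\varrho\le3\hat\kappa^2$ lies in a tube of $\eps'$-cylindrical points. The maximum principle and Lemma \ref{barrier}, with $c=3$, give
$$|\nabla\Rm|\le Ce^{-\gamma\hat\kappa}\hat\kappa^{2\nu}\qquad\text{for }\varrho\le\tfrac52\hat\kappa^2,$$
where $C$ is independent of $K,\tau_0,\tau_1$. Integration along geodesics from $p$ bounds $\operatorname{dist}(\Rm,\mathcal O)$ in the same way, with an extra factor $\hat\kappa^2$. If $K$ is large, compactness shows that the points with $\varrho\le2\hat\kappa^2$ are $\eps$-cylindrical up to time $\tau_1+1$. This proves the claim.

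Interpolating with Shi's estimates, we conclude that $\nabla\Rm=O_\gamma$ on $\varrho\le\kappa^2$, and that $\Rm$ is within $O_\gamma$ of $\mathcal O$ there.

\emph{Coordinates at one time.} Let $e$ be a unit eigenfield for the smallest Ricci eigenvalue on the tube. Then $\nabla e=O_\gamma$. On a neck of unit length around $p$, which is simply connected, we therefore have $e^\flat=df+O_\gamma$ for some function $f$. The level set of $f$ through $p$ is a sphere with second fundamental form $O_\gamma$. By the Gauss equation it can be parametrized so that its metric is $g_S+O_\gamma$. We flow this sphere along $e$. Since $\Lie_e\tilde g=O_\gamma$, the resulting embedding pulls $\tilde g$ back to $\bar g+O_\gamma$.

Any two such embeddings, with $p$ at $\sigma=O_\gamma$, agree up to $O_\gamma$ after composing one of them with an element of $O(n+1)\times\mathbb Z_2$. On $\sigma=0$ this is the stability of isometries of the round sphere. It extends along the axis because both embeddings send $\partial_\sigma$ to $\pm e+O_\gamma$.

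\emph{Dependence on time.} Let $\phi_i$ be such an embedding at the integer time $i$. As an endomorphism, the Ricci tensor satisfies
$$\partial_\tau\Ric=\Delta\Ric+2\Rm(\Ric)-\Ric=O_\gamma .$$
Integrating $\partial_\tau\tilde g=\tilde g-2\Ric$, we see that $\phi_i(e^{(i-\tau)/2}\sigma,\cdot)$ pulls $\tilde g(\tau)$ back to $\bar g+O_\gamma$ for $|\tau-i|\le1$. This family has velocity $Z_0$. We compose the $\phi_i$ successively with isometries, so that consecutive families differ by $O_\gamma$. Interpolating between them with a cut-off in time gives the gauge.
\end{proof}

\section{Linear Analysis on The Cylinder}\label{linear}

On vector fields let $L_1=\Delta-\frac\sigma2\partial_\sigma+\frac12$. Then $L(\Lie_Y\bar g)=\Lie_{L_1Y}\bar g$. This identity and the separation of variables below are standard; see \cite{Bre,CM}. We define
$$G_\lambda=\{\Lie_Y\bar g:\ Y\in\ker(L_1+\lambda)\}.$$
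The Killing fields are spanned by the rotations, which lie in $\ker L_1$, and by $\partial_\sigma$, which has eigenvalue $\frac12$.

Write $L=\partial_\sigma^2-\frac\sigma2\partial_\sigma+L_S$. If $\xi$ is independent of $\sigma$ and $L_S\xi=-\mu\xi$, then $H_j\xi\in\ker(L+\mu+j/2)$. Such tensors form a basis. Let $E^+_\lambda$ be the span of those with $\mu>0$ and $\mu+j/2=\lambda$. We define $N_\lambda$ as the orthogonal complement of $G_\lambda\cap E_\lambda^+$ in $E^+_\lambda$.

\begin{lem}\label{spec}
The spectra of $L_S$, $L$ and $L_1$ lie in $\Sigma$. The splitting \eqref{split} holds, and $N_0=0$.
\end{lem}

\begin{proof}
A symmetric tensor is the sum of a multiple of $d\sigma^2$, a mixed term, a trace-free tensor on the sphere, and a multiple of $g_S$. On these four parts $2\Rm$ acts by $0$, $0$, $-\frac1{n-1}$ and $1$. The rough Laplacian on tensors over the unit sphere has integer eigenvalues. This gives the first assertion.

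It also shows that $\mu>0$ except for $\xi=g_S$, $d\sigma^2$ and $\theta g_S$, where $\theta$ is a first spherical harmonic. The last two families lie in $G_\lambda+E^+_\lambda$, because
\begin{gather*}
\Lie_{H_{j+1}\partial_\sigma}\bar g=2(j+1)H_j\,d\sigma^2,\\
\Lie_{H_j\nabla\theta}\,\bar g=-\tfrac1{n-1}H_j\theta g_S+jH_{j-1}(d\sigma\otimes d\theta+d\theta\otimes d\sigma).
\end{gather*}
So the three spaces in \eqref{split} span. Averaging over $O(n+1)$ annihilates $E^+_\lambda$ and turns a Lie derivative into a multiple of $d\sigma^2$. Hence the sum is direct. Finally, $E_0^+=0$.
\end{proof}

\begin{lem}\label{lin}
Let $\mathcal A$ be $L$ or $L_1$, and let $0<\beta<\beta'$.
\begin{enumerate}
\item Let $\kappa=\tau$. If $F=O_\beta$, then $(\partial_\tau-\mathcal A)k=F$ has a solution $k=O_\beta$. If $k=O_\beta$ and $(\partial_\tau-\mathcal A)k=O_{\beta'}$, then
$$k=\sum_{\beta\le\lambda<\beta'}e^{-\lambda\tau}w_\lambda+O_{\beta'},\qquad w_\lambda\in\ker(\mathcal A+\lambda).$$
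\item Let $\beta'|\kappa'|\le\frac1{4n}$ for large $\tau$. If $F=O_\beta$, there are $k=O_\beta$ and $F_0=O_\beta$ with $F_0(\tau)\in\ker\mathcal A$ and $(\partial_\tau-\mathcal A)k=F-F_0$. If $k=O_\beta$ and $(\partial_\tau-\mathcal A)k=F_0+O_{\beta'}$ for an $F_0$ of this kind, then
$$k=k_0+O_{\beta'},\qquad k_0(\tau)\in\ker\mathcal A,\qquad k_0'=F_0+O_{\beta'} .$$
\end{enumerate}
\end{lem}

\begin{proof}
Cut off the given tensor at $|\sigma|\sim c\kappa^2$. This creates errors of weighted $L^2$ norm $O(e^{-c'\kappa^4})$. Now apply Duhamel's formula. In part 1, modes which decay more slowly than the source are integrated from $\tau=\infty$, and the others from the initial time. In part 2 we do the same for the unstable and stable modes respectively, and retain the projection to the kernel. These integrals are controlled because nonzero eigenvalues have modulus at least $\frac1{2(n-1)}>\frac1{4n}$. All assertions follow in the weighted $L^2$ norm. Interior estimates then give them on every fixed set $|\sigma|\le R$.

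Outside such a set we use $\Box|z|\le|z|+|(\partial_\tau-\mathcal A)z|$ and Lemma \ref{barrier}. In the existence statements, the solution is defined on the whole cylinder and has polynomial growth. We compare it with the first summand of $\Psi$, for the exponent $\beta-\eps$. In the other statements, the remainder $z$ is bounded and satisfies $(\partial_\tau-\mathcal A)z=O_{\beta'}$. We compare it with $\Psi$, for the exponent $\beta'-\eps$, and then halve $c$. Interior estimates on parabolic balls of radius $\kappa^{-2}$ bound the derivatives.
\end{proof}

Let $V(g)^l=g^{ij}(\Gamma^l_{ij}-\bar\Gamma^l_{ij})$ be DeTurck's vector field. Its linearization at $\bar g$ is $Bk=\operatorname{div}k-\frac12\nabla\operatorname{tr}k$.

\begin{lem}\label{gauge}
Let $(g_a,Z_a)=(\bar g,Z_0)+O_\gamma$. Let $\phi$ be a gauge with $(g_\phi,Z_\phi)=(g_a,Z_a)+O_\beta$, where $\beta\ge\gamma$. Put
$$k=g_\phi-g_a,\qquad X=Z_\phi-Z_a-Bk .$$
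Then
\begin{equation}\label{keq}
(\partial_\tau-L)k=\Lie_X\bar g-\F(g_a,Z_a)+O_{\beta+\gamma}.
\end{equation}
If $Y$ and $\partial_\tau Y$ are $O_\beta$, replacing $\phi$ by $\phi\circ\exp(-Y)$ has the effect
\begin{equation}\label{change}
k\mapsto k-\Lie_Y\bar g+O_{\beta+\gamma},\qquad X\mapsto X-(\partial_\tau-L_1)Y+O_{\beta+\gamma}.
\end{equation}
\end{lem}

\begin{proof}
Linearize $\F$ at $(\bar g,Z_0)$ and use
$$k-2D\!\Ric(k)+\Lie_{Z_0}k+\Lie_{Bk}\bar g=Lk .$$
Every omitted term contains a factor $O_\beta$ and a factor $O_\gamma$. This gives \eqref{keq}. Under the change of gauge, the velocity changes by $-\partial_\tau Y+[Z_0,Y]+O_{\beta+\gamma}$. We have $B\Lie_Y\bar g=\Delta Y+\Ric(Y)$ and $L_1Y=\Delta Y+\Ric(Y)+[Z_0,Y]$, which gives \eqref{change}.
\end{proof}

\section{The Neutral Case}\label{neutral}

For a function $U(\sigma,\tau)$, consider the pair
\begin{equation}\label{warp}
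g=d\sigma^2+e^{2U}g_S,\qquad Z=-\Big(\frac\sigma2+nU_\sigma+n\int_0^\sigma U_\sigma^2\Big)\partial_\sigma .
\end{equation}
As in \cite{AK07,Mah}, one computes $\F(g,Z)=2(U_\tau-L_0U-\mathcal N(U))e^{2U}g_S$, where
$$L_0=\partial_\sigma^2-\tfrac\sigma2\partial_\sigma+1,\qquad\mathcal N(U)=\tfrac12(1-e^{-2U}-2U)-nU_\sigma\int_0^\sigma U_\sigma^2 .$$
We solve $\F=0$ formally by $U=\sum_{j\ge1}\alpha^jU_j$ and $\alpha'=\sum_{j\ge2}b_j\alpha^j$, with $U_1=H_2$. At order $j\ge2$, the equation prescribes $L_0U_j-b_jH_2$ as a polynomial built from earlier terms. Since $L_0H_i=(1-i/2)H_i$, this determines $b_j$ and a polynomial $U_j\perp H_2$.

From $H_2^2=H_4+8H_2+8$ we get $b_2=-8$ and $U_2=8-H_4$. Next, $b_3$ is the coefficient of $H_2$ in
$$-2H_2U_2+\tfrac23H_2^3-\tfrac{8n}3\sigma^4,$$
which is $80+80-32n$.

Fix $J\ge3$ and truncate both series at order $J$. Denote the second by $b(\alpha)$, and denote the pair \eqref{warp} by $(g[\alpha],Z[\alpha])$.

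\begin{prop}\label{center}
Suppose that $\omega\le Ce^{-\kappa}$, and that $J|\kappa'|\le\frac1{4n}$ for large $\tau$. For each $\beta=1,\dots,J$ there are a gauge and a function $\alpha(\tau)=O_1$ such that
$$(g_\phi,Z_\phi)=(g[\alpha],Z[\alpha])+O_\beta,\qquad\alpha'=b(\alpha)+O_\beta .$$
\end{prop}

\begin{proof}
For $\beta=1$, take $\alpha=0$ and apply Proposition \ref{first}. Assume the statement for some $\beta<J$. Then
$$\F(g[\alpha],Z[\alpha])=2(\alpha'-b(\alpha))H_2g_S+O_{\beta+1}.$$
We use Lemma \ref{gauge} with $\gamma=1$. By Lemma \ref{lin} and \eqref{change}, we can arrange that $X=X_0+O_{\beta+1}$ with $X_0(\tau)\in\ker L_1$. Lemma \ref{lin}, applied to \eqref{keq}, and Lemma \ref{spec} now give
$$k=2a(\tau)H_2g_S+\Lie_{Y_0(\tau)}\bar g+O_{\beta+1}.$$
Here $a$ and $Y_0$ are $O_\beta$, and $Y_0\in\ker L_1$ is orthogonal to the rotations. They also give
$$a'=b(\alpha)-\alpha'+O_{\beta+1},\qquad Y_0'=X_0-\Omega+O_{\beta+1},$$
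where $\Omega(\tau)$ is a rotation field.

Change the gauge by $Y_0$ and replace $\alpha$ by $\alpha+a$. Up to $O_{\beta+1}$, the second operation changes the model by $(2aH_2g_S,\,B(2aH_2g_S))$, so it does not affect $X$. We now have $k=O_{\beta+1}$, $X=\Omega+O_{\beta+1}$ and $\alpha'=b(\alpha)+O_{\beta+1}$. Finally, compose $\phi$ with the path of rotations generated by $-\Omega$. This preserves the model and removes $\Omega$.
\end{proof}

\begin{prop}\label{dich}
Let $\gamma=\frac1{12n}$. If $e^{\gamma\tau}\omega(\tau)$ is unbounded, then case 1 of Theorem \ref{main} holds.
\end{prop}

\begin{proof}
Put $D(\tau)=\sup_{\tau'\ge\tau_0}e^{-\gamma|\tau-\tau'|}\omega(\tau')$. Then $\kappa=-\log D$ is a clock with $|\kappa'|\le\gamma$. Proposition \ref{center} with $J=3$ gives
$$\alpha'=-8\alpha^2+O(D^{5/2}),\qquad \omega\le C|\alpha|+CD^{5/2},\qquad|\alpha|\le CD .$$
The last bound holds because the smallest Ricci eigenvalue of $g[\alpha]$ near $\sigma=0$ is $-2n\alpha+O(\alpha^2)$.

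Let $\tau'$ attain the supremum defining $D(\tau)$. Since $e^{\gamma\tau}D(\tau)\to\infty$, we have $\tau'\to\infty$ as $\tau\to\infty$. Moreover $D(\tau')=\omega(\tau')$, and $D(s)=e^{-\gamma|s-\tau'|}D(\tau')$ for $s$ between $\tau$ and $\tau'$. Therefore
$$|\alpha(\tau')|\ge cD(\tau'),\qquad|\alpha(\tau)-\alpha(\tau')|\le CD(\tau')^2 .$$
It follows that $|\alpha|\ge cD/2$ for all large $\tau$. Hence $\alpha'=-(8+o(1))\alpha^2$, so $8\tau\alpha\to1$ and $\omega$ is comparable to $1/\tau$.

We can now apply Proposition \ref{center} with $\kappa=\log\tau$ and any $J\ge4$. The new $\alpha$ still satisfies $8\tau\alpha\to1$, by the formula for the Ricci eigenvalue. A primitive of $1/b$ is
$$\mathcal T(\alpha)=\frac1{8\alpha}-\frac{5-n}2\log\alpha+O(\alpha),$$
and $\frac d{d\tau}\mathcal T(\alpha)=1+O_{J-2}$. So $\mathcal T(\alpha)=\tau+\mathrm{const}+O_{J-3}$. This gives \eqref{alpha}, and shows that $\alpha$ is within $O_{J-1}$ of an exact solution of $\alpha'=b(\alpha)$. Continuing the induction to a larger $J$ changes $\alpha$ only by $O_4$, so $C$ does not depend on $J$.
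\end{proof}

\section{The Exponential Case}\label{exp}

From now on $\kappa=\tau$ and $\gamma=\frac1{12n}$.

\subsection{Approximate Solutions}\label{models}

All the metrics $dx^2+\vt g_S$ have the same connection $\bar\nabla$. We use it to define $V$ and the Ricci--DeTurck operator
\begin{align*}
\E(g)&=\partial_tg+2\Ric(g)-\Lie_{V(g)}g\\
&=\partial_tg-g^{ij}\bar\nabla_i\bar\nabla_jg+g^{-1}*g^{-1}*\bar\nabla g*\bar\nabla g+g^{-1}*g*\overline{\Rm}.
\end{align*}
In the variables $(\sigma,\tau)$, the equation $\E=0$ becomes $\F(g,Z_0+V(g))=0$.

Suppose first that the data are finite. Put
$$\rho^2=\vt+W(x),\qquad q=\rho_x,\qquad r^2=x^2+\vt,\qquad G=dx^2+\rho^2g_S .$$
We expand in $\rho$ and $\log\rho$, in the spirit of the Fuchsian expansions of \cite{KL}, and treat $q$ as an additional variable. Tensors are recorded by their components in $G$-orthonormal frames. With this convention,
\begin{equation}\label{EG}
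\rho^2\E(G)=(4q^2-W'')\,g_S-2nq^2\,dx^2 .
\end{equation}
The scale invariant derivatives $D_t=\rho^2\partial_t$ and $D_x=\rho\partial_x$ satisfy
\begin{equation}\label{rules}
\begin{aligned}
D_tx&=0,& D_t\rho&=-\rho/2,& D_tq&=q/2,\\
D_xx&=\rho,& D_x\rho&=q\rho,& D_xq&=W''/2-q^2 .
\end{aligned}
\end{equation}
Differentiating the frame in $x$ only produces factors $q$ and $W''$. When these vanish we recover the equation on the cylinder. Thus
\begin{equation}\label{Peq}
\rho^2\E(G+P)=\rho^2\E(G)+(D_t-D_x^2-L_S)P+\mathcal Q(P).
\end{equation}
The remainder $\mathcal Q$ is analytic in $P$, and polynomial in $q$, $W''$ and the first two scale invariant spatial derivatives of $P$. Each of its terms is either at least quadratic in $P$, or linear in $P$ with a factor $q$ or $W''$.

We solve \eqref{Peq} by a formal sum of monomials
$$x^iq^j\rho^a(\log\rho)^l\xi,\qquad i,j,l\in\mathbb Z_{\ge0},\quad 0\le a\in2\Sigma .$$
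Here $\xi$ is a finite sum of eigentensors of $L_S$. Equivalently, the rotations of $\xi$ span a finite dimensional space, so this class is closed under the operations in $\mathcal Q$. We regard $x,q,\rho,\log\rho$ as independent symbols, differentiated by \eqref{rules}. The monomial above is given the \emph{degree} $i+j/2+a$.

The part of $D_t-D_x^2-L_S$ which preserves degree is
$$\D=D_t-L_S-\rho^2\partial_x^2,$$
where $\partial_x$ now acts only on the factor $x^i$. The rest raises degree. If $L_S\xi=-\mu\xi$ and $f$ is a polynomial, then $D_t-L_S$ acts on $x^iq^j\rho^af(\log\rho)\xi$ by
$$f\mapsto\Big(\mu+\frac{j-a}2\Big)f-\frac12f' .$$
This map is onto. When it is not invertible, we choose the preimage with $f(0)=0$. Since $\rho^2\partial_x^2$ lowers $i$, a finite Neumann series gives a right inverse $\D^{-1}$ which preserves degree.

For a mode $H_j\xi\in E^+_\lambda$, set
$$\widehat{H_j\xi}=\rho^{2\mu}\cdot\rho^jH_j(x/\rho)\,\xi ,$$
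and extend linearly. Because $\mu>0$, this is a sum of allowed monomials. It has degree $2\lambda$ and is annihilated by $\D$. We define $P$ by
\begin{equation}\label{rec}
P=\sum_\lambda\hat v_\lambda-\D^{-1}\Big(\rho^2\E(G)+(\rho^2\partial_x^2-D_x^2)P+\mathcal Q(P)\Big).
\end{equation}
In each degree, the right side involves only terms of $P$ of lower degree. So \eqref{rec} has a unique solution with all degrees positive and finitely many monomials in each degree. It solves $\E(G+P)=0$ formally. The construction commutes with $O(n+1)\times\mathbb Z_2$.

For arbitrary data, we define $g^{[N]}$ by keeping the data of order at most $N/2$, and then the monomials of $P$ of degree at most $N$.

\begin{lem}\label{model}
\begin{enumerate}
\item Let $W$ have first term $c_mx^m\ne0$, and let $N\ge m$ and $\eps>0$. In the region $\rho^2\ge\eps(\vt+|x|^m)$ we have, as $r\to0$,
$$g^{[N]}-G=o(1),\qquad\rho V(g^{[N]})=o(1),\qquad\rho^2\E(g^{[N]})=O(r^N),$$
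with all scale invariant derivatives.
\item There is a formal solution $\bar g+\sum_{0<\lambda\in\Sigma}e^{-\lambda\tau}h_\lambda$ of $\F(g,Z_0+V(g))=0$ which agrees with $\vt^{-1}g^{[N]}$ up to $O_{N/2-1}$, for every $N>2$. The $h_\lambda$ are polynomial in $\sigma,\tau$ and satisfy \eqref{triang}.
\end{enumerate}
\end{lem}

\begin{proof}
In the region of part 1 we have $cr^{m/2}\le\rho\le Cr$ and $|q|\le C|x|^{m/2-1}\le Cr^{1/2}$. A monomial of degree $d$ is therefore $O(r^d|\log r|^l)$. The residual of the truncation contains only degrees larger than $N$, and \eqref{rules} does not lower degrees. Part 1 follows by Taylor's theorem.

For part 2, substitute
$$x=e^{-\tau/2}\sigma,\qquad\rho^2=e^{-\tau}\Big(1+\sum c_me^{(1-m/2)\tau}\sigma^m\Big),\qquad q=W'/2\rho,$$
and expand. A monomial of degree $d$ contributes only terms $e^{-\lambda\tau}$ with $d/2\le\lambda\in\Sigma$, and their coefficients are polynomial. It remains to prove \eqref{triang}, which also shows that the coefficients stabilize as $N\to\infty$.

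Adding a mode $v_\lambda$ changes $P$ by $\hat v_\lambda$ and by terms of higher degree. So it changes the series by $e^{-\lambda\tau}v_\lambda$ and by terms of higher order.

Now add $cx^m$ to $W$, and let $\lambda=m/2-1$. By \eqref{EG} and \eqref{rec}, $P$ contains no monomial $q(\log\rho)^l\xi$. Hence the formal expression $P$ changes by $\D^{-1}((cx^m)''g_S)$ and by terms of degree larger than $m-2$. The values of $\log\rho$ and $q$ change at order $e^{-\lambda\tau}$, which affects the monomials of $P$ only at higher order. The metric $G$ contributes $ce^{-\lambda\tau}\sigma^mg_S$. Thus the first change in the series is $e^{-\lambda\tau}f(\sigma)g_S$, where $f$ is a polynomial with leading term $c\sigma^m$. This change solves $\partial_\tau h=Lh$, so $f=cH_m$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{defn}\label{hasdata}
A neckpinch \emph{has data $(W,v)$} if for every $\beta>0$ there is a gauge such that
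\begin{equation}\label{Sbeta}
g_\phi=\bar g+\sum_{\lambda<\beta}e^{-\lambda\tau}h_\lambda+O_\beta,\qquad Z_\phi=Z_0+V(g_\phi)+O_\beta .
\end{equation}
\end{defn}

\begin{prop}\label{induct}
Suppose that \eqref{Sbeta} holds for one $\beta\ge\gamma$ and some data of order less than $\beta$. Then these extend to data of the neckpinch. The data of a neckpinch are unique up to $O(n+1)\times\mathbb Z_2$.
\end{prop}

\begin{proof}
Let $g_a$ be the series of the given data, summed over $\lambda<\beta+\gamma$, and let $Z_a=Z_0+V(g_a)$. Then $\F(g_a,Z_a)=O_{\beta+\gamma}$. In the notation of Lemma \ref{gauge}, solve $(\partial_\tau-L_1)Y=X$ by Lemma \ref{lin}, and change the gauge by $Y$. Now $X=O_{\beta+\gamma}$, so $(\partial_\tau-L)k=O_{\beta+\gamma}$.

The interval $[\beta,\beta+\gamma)$ contains at most one $\lambda\in\Sigma$. Lemma \ref{lin} and \eqref{split} give
$$k=e^{-\lambda\tau}\big(\Lie_{Y_\lambda}\bar g+cH_{2\lambda+2}\,g_S+v_\lambda\big)+O_{\beta+\gamma},$$
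with no main term if there is no such $\lambda$. Changing the gauge by $e^{-\lambda\tau}Y_\lambda$ removes the first summand and keeps $X=O_{\beta+\gamma}$. By \eqref{triang}, adjoining $c$ and $v_\lambda$ to the data accounts for the other two. So \eqref{Sbeta} holds for $\beta+\gamma$, and we continue inductively.

For uniqueness, let $\phi$ and $\phi'$ satisfy \eqref{Sbeta} to very high order for two sets of data. In either gauge the coordinate of $p$ is bounded and solves $\sigma'=\sigma/2+O_\gamma$, so it is $O_\gamma$. As in Proposition \ref{first}, the map $\phi_\tau^{-1}\circ\phi'_\tau$ is then within $O_\gamma$ of $O(n+1)\times\mathbb Z_2$. Its time derivative is $O_\gamma$, since both velocities are $Z_0+O_\gamma$. Hence it converges to an isometry. After acting on one set of data by this isometry, we have $\phi'=\phi\circ\exp Y$ with $Y=O_\gamma$.

Suppose that $Y=O_\beta$ and that the data agree below order $\beta$. The velocity condition in \eqref{Sbeta} gives $\partial_\tau Y=O_\beta$ and then, by \eqref{change}, $(\partial_\tau-L_1)Y=O_{\beta+\gamma}$. Thus $Y=e^{-\lambda\tau}Y_\lambda+O_{\beta+\gamma}$. Comparing the two metrics, we see that $\Lie_{Y_\lambda}\bar g$ equals the difference of the two tensors $c_{2\lambda+2}H_{2\lambda+2}g_S+v_\lambda$. By \eqref{split} both sides vanish. No nonzero Killing field has $\lambda>0$, so $Y=O_{\beta+\gamma}$. By induction the data agree to any given order, up to an isometry. Compactness of the group provides one isometry for all orders.
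\end{proof}

If $e^{\gamma\tau}\omega$ is bounded, Proposition \ref{first} gives \eqref{Sbeta} with $\beta=\gamma$, and Proposition \ref{induct} gives case 2. Otherwise Proposition \ref{dich} gives case 1. The two cases exclude each other because $\omega$ decays at different rates in them. This proves Theorem \ref{main}.

\subsection{Proof of Theorem \ref{outer}}

Let $W\neq0$, fix $c,\eps>0$, and write $g_a=g^{[N']}$. In this subsection $W$ is truncated as in $g_a$. For small $x_0\ne0$, define a time $t_1$ and an interval $I$ by
$$|x_0|=c\,\tau_1^2\sqrt{\vt_1},\qquad I=\{|x-x_0|\le\tau_1^{3/2}\sqrt{\vt_1}\}.$$
Let $t_2=T$ if $W(x_0)>0$, and $t_2=T-(1+\eps)|W(x_0)|$ if $W(x_0)<0$.

\begin{lem}\label{stab}
Given $N$, let $N'$ be large in terms of $n,m,\eps,N$. Suppose that embeddings $\phi_{t_1}$ of $I\times\mathbb S^n$ satisfy $\phi_{t_1}^*g(t_1)-g_a(t_1)=O(|x_0|^{N'/2})$ as $x_0\to0$, with all scale invariant derivatives. Continue them by $\partial_t\phi_t=d\phi_t(V(g_a))$. Then, for small $x_0$, the scale invariant $C^2$ norm of $\phi_t^*g-g_a$ at $x=x_0$ is at most $|x_0|^N$ for all $t\in[t_1,t_2)$.
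\end{lem}

\begin{proof}
On $I$ we have $W=(1+o(1))W(x_0)$. So $\rho^2$ is comparable to
$$\ell^2=\vt+\max\{W(x_0),0\},$$
and Lemma \ref{model} applies. When $x_0$ is small, $g_a$ has bounded geometry at scale $\ell$, with constants independent of $N'$.

Divide $[t_1,t_2)$ into steps of length $\eta\ell^2$, for a small fixed $\eta$; the last step may be shorter. There are $O(\tau_1)$ steps, and the sum of their scales $\ell$ is $O(\sqrt{\vt_1})$. Pull both metrics back by the flow of $-V(g_a)$, which moves points by $o(\ell)$ in each step. Then $g$ solves Ricci flow, and $g_a$ solves it up to $O(|x_0|^{N'})$.

Let $k$, $\mathcal A$ and $\mathcal S$ be the differences of the two metrics, connections and curvature tensors. Suppose that at the start of step $j$ the metrics are $C^2$-close at scale $\ell$ over an interval $I_j$. Rescale so that $\ell=1$. Let $e_j$ be the supremum of $\int(|k|^2+|\mathcal A|^2+|\mathcal S|^2)$ over slabs of unit length in $I_j$.

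By pseudolocality, during this step the curvature of $g$ is bounded and the two metrics are equivalent, at distance at least $1$ from the ends of $I_j$. Kotschwar's inequalities for the difference of two flows \cite{Kot} then read
\begin{gather*}
|\partial_tk|\le Cy,\qquad|\partial_t\mathcal A|\le C(y+|\nabla\mathcal S|),\\
|(\partial_t-\Delta)\mathcal S-\operatorname{div}\mathcal U|\le Cy,\qquad|\mathcal U|\le Cy .
\end{gather*}
Here $y=|k|+|\mathcal A|+|\mathcal S|+|x_0|^{N'/2}$, and the last summand accounts for the residual of $g_a$.

Let $R=\tau_1^{5/4}$, and obtain $I_{j+1}$ by removing length $2R$ from each end of $I_j$. For $x'\in I_{j+1}$, integrate $|k|^2+|\mathcal A|^2+|\mathcal S|^2$ against $\zeta^2e^{-|x-x'|}$. Here $x$ is frozen at the start of the step, and $\zeta$ cuts off between distances $R$ and $R+1$ from $x'$. Differentiate in time and integrate by parts. The term $-2|\nabla\mathcal S|^2$ absorbs all other terms containing $\nabla\mathcal S$, and Gronwall's inequality gives
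$$e_{j+1}\le C\big(e_j+|x_0|^{N'}+e^{-R}\big).$$
The same bound holds during the step. Note that $e^{-R}$ is smaller than every power of $|x_0|$. Since there are $O(\tau_1)$ steps, we obtain $e_j\le|x_0|^{N'-C}$ with $C$ independent of $N'$.

Shi's estimates bound the derivatives of curvature, using the preceding step or the initial closeness. Integrating the flow equation, each fixed derivative of $k$ grows by at most a constant factor per step. It is therefore at most $|x_0|^{-C}$, again with $C$ independent of $N'$. By interpolation, $|k|_{C^2}\le|x_0|^N$ over $I_{j+1}$ if $N'$ is large. This closes the induction. The total length removed is $O(R\sqrt{\vt_1})=o(|I|)$, so $x_0$ remains in every $I_j$.
\end{proof}

We now prove Theorem \ref{outer}. Take a gauge satisfying \eqref{Sbeta} on $|\sigma|\le4c\tau^2$ with $\beta=N'$. By Lemma \ref{model} it satisfies the hypothesis of Lemma \ref{stab}.

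In part 1 we can let $x_0\to0$ with $W(x_0)<0$. At $x_0$, and for $t$ close to $t_2$, we have $\rho^2\le2\eps\vt$. Lemma \ref{stab} shows that $\vt|\Rm|\ge c(n)/\eps$ there. As $\eps$ is arbitrary, the flow is not Type-I.

For part 2, write the gauge in the variables $(x,t)$. It moves by $\partial_t\phi=d\phi(V(g_a)+X)$, where $X$ is $O_{N'/2-1}$ after rescaling. Let $\chi$ be a cut-off equal to $1$ for $|\sigma|\le c\tau^2/4$ and to $0$ for $|\sigma|\ge c\tau^2/2$. Starting from $\phi_{t_0}$ at a late time $t_0$, solve the transport equation
$$\partial_t\hat\phi=d\hat\phi\,(V(g_a)+\chi X).$$
Its characteristics move by $o(\sqrt{\vt_0})$ in $x$. So $\hat\phi_t$ is an embedding of a fixed set $|x|\le\delta$ for all $t\in[t_0,T)$.

A backward characteristic from $|\sigma|\le2c\tau^2$ enters the region where $\chi=1$ within a bounded interval of $\tau$, and then stays there. Hence $\hat\phi$ differs from $\phi$ by $O_{N'/2-1}$ on $|\sigma|\le2c\tau^2$, which gives the required estimate in that region. After decreasing $\delta$, every other point $(x_0,t)$ is covered by Lemma \ref{stab}, because $\chi$ vanishes near $I$ for $t\ge t_1$. This proves Theorem \ref{outer}.

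\section{Construction of The Examples}\label{construction}

The necessity in Theorem \ref{exist} follows from Theorem \ref{outer}. For sufficiency, if $W=0$ we first replace it by $x^m$ with $m$ even and $m>2\Lambda+4$. So we may assume that $W$ is a polynomial whose first term $c_mx^m$ has $c_m>0$ and $m\ge4$ even.

As in \cite{BK,AV,AIK,Sto}, we use a barrier outside the parabolic region and spectral theory inside it. We combine them into a right inverse for the linearized operator, which replaces the usual topological argument.

\subsection{The Weighted Spaces}

Let $N$ be large and let $\delta$ be small in terms of $N$. Embed $[-2\delta,2\delta]\times\mathbb S^n$ in $M$ as a spherical shell. Extend $dx^2+g_S$ to a metric on $M$, and use its connection to define $V$ and $\E$. For $x\ne0$, the metric $g^{[N]}$ is smooth up to $t=T$. We may thus extend it from $|x|\le\delta$ to metrics $g_a(t)$ on $M$ which are smooth up to $t=T$ away from $\{x=0\}$. By Lemma \ref{model}, $\E(g_a)$ is bounded.

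We work on $0<\vt\le\vt_0$, and $o(1)$ now refers to $\vt_0\to0$. Choose a smooth nondecreasing function $\zeta(z)\le z$ which equals $z$ for $z\le1$ and is constant for $z\ge2$. Define
$$\ell^2=\vt+\vt_0\,\zeta(W/\vt_0),\qquad w=\ell^{-A}\min\{r,r_0\}^\nu,\qquad r_0^\nu=\vt_0^{(A+1)/2}.$$
Both $\ell$ and $w$ extend to $M$ as functions of $t$ alone outside the neck. At scale $\ell$, the metric $g_a$ and the background connection have bounded geometry, with constants depending only on $n$ once $\vt_0$ is small.

Let $\E'$ be the linearization of $\E$ at $g_a$. Its principal part is $\partial_t-\Delta$. Its lower order coefficients are $O(\ell^{-1})$ and $O(\ell^{-2})$. Therefore
\begin{equation}\label{sub}
(\partial_t-\Delta)|k|^2\le(C_0-1)\ell^{-2}|k|^2+2\langle k,\E'k\rangle,\qquad C_0=C_0(n)\ge2 .
\end{equation}
We choose the constants in the following order. First $A=C_0+2$. Next we take $\nu>m(A+1)$ so that $\beta=(\nu-A)/2$ satisfies $\beta>\Lambda$ and $\beta\notin\Sigma$. Then we take $N\ge\nu+2$, then $\delta$, and finally $\vt_0$.

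Let $\|k\|_{\mathcal X}$ be the supremum of $w^{-1}$ times the scale invariant parabolic $C^{2,1/2}$ norm of $k$, over parabolic balls of radius comparable to $\ell$. Define $\|F\|_{\mathcal Y}$ in the same way from the $C^{0,1/2}$ norm of $\ell^2F$. We claim that
\begin{equation}\label{small}
\sup w=o(1),\qquad\|\E(g_a)\|_{\mathcal Y}=o(1).
\end{equation}
Indeed, $\ell^2\ge c\min\{r^m,\vt_0\}$, so $w\le C(r_0^{\nu-mA/2}+\vt_0^{1/2})$. Where $r\le r_0$, we have $\ell^2\E(g_a)=O(r^N)$ and $w\ge r^\nu$. Elsewhere $\ell^2\E(g_a)=O(\vt_0)$ and $w\ge c\vt_0^{1/2}$.

\begin{prop}\label{inverse}
For small $\vt_0$, the operator $\E':\mathcal X\to\mathcal Y$ has a right inverse whose norm is bounded independently of $\vt_0$.
\end{prop}

\begin{proof}
\emph{The barrier.} The function $\ell$ varies in space only where $W\le2\vt_0$. There $W''$ and $W'^2/W$ are $o(1)$. Hence $|\nabla\log\ell|=o(\ell^{-1})$ and $|\Delta\log\ell|=o(\ell^{-2})$, while $\partial_t\ell^2=-1$. It follows that
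$$(\partial_t-\Delta)\ell^{-2A}\ge(A-o(1))\ell^{-2A-2}.$$
For $r\le r_0$ we likewise get
$$(\partial_t-\Delta)w^2\ge\big(A-o(1)-C\ell/r\big)\ell^{-2}w^2,$$
and $\ell/r\le C((1+|\sigma|)^{-1}+r_0)$ there.

Let $\chi_R(\sigma)$ be a cut-off equal to $1$ for $|\sigma|\le R$ and to $0$ for $|\sigma|\ge2R$. A minimum of supersolutions is a supersolution. So for large $R$ and $K$, independent of $\vt_0$,
\begin{equation}\label{super}
\big(\partial_t-\Delta-C_0\ell^{-2}+2K\vt^{-1}\chi_R\big)w^2\ge\ell^{-2}w^2\qquad\text{on }M .
\end{equation}
Given $F$ with $\|F\|_{\mathcal Y}=1$, solve
$$\E'k_1+K\vt^{-1}\chi_Rk_1=F$$
on $M$, with zero initial data. By \eqref{sub}, \eqref{super} and the maximum principle, $|k_1|\le w$. Schauder estimates give $\|k_1\|_{\mathcal X}\le C$.

\emph{The parabolic region.} It remains to solve for the source $K\vt^{-1}\chi_Rk_1$. In self-similar variables this becomes a tensor $F_2$ supported in $|\sigma|\le2R$, of size $Ce^{-\beta\tau}$. Solve $(\partial_\tau-L)k_2=F_2$ on the cylinder, integrating the modes with $\lambda<\beta$ from infinity and the others from $\tau_0$. Since $\beta\notin\Sigma$, the weighted $L^2$ norm of $k_2$ is at most $Ce^{-\beta\tau}$.

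The initial value of $k_2$ is a combination of the finitely many modes with $\lambda<\beta$, with coefficients $O(e^{-\beta\tau_0})$. These modes have degree less than $2\beta+2$ in $\sigma$. For large $|\sigma|$, the function $e^{-\beta\tau}|\sigma|^{2\beta+3}$ is a supersolution of $\Box-1$, and $|k_2|$ is a subsolution. Local estimates and the maximum principle give
$$|k_2|\le Ce^{-\beta\tau}(1+|\sigma|)^{2\beta+3}.$$
Schauder estimates in the variables $(x,t)$ give the same bound for the local $C^{2,1/2}$ norms.

\emph{Gluing.} Undo the rescaling and put $k=k_1+\chi_{R'}k_2$, with $R'\gg R$. For small $\vt_0$, the weight $w$ is comparable to $e^{-\beta\tau}(1+|\sigma|)^\nu$ on $|\sigma|\le2R'$, and $\nu\ge2\beta+4$. So $\|k\|_{\mathcal X}\le C$, and the cut-off contributes at most $C/R'$ to $\|\E'k-F\|_{\mathcal Y}$. On $|\sigma|\le2R'$, the rescaled coefficients of $\E'$ converge to those of $\partial_\tau-L$. Thus
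$$\|\E'k-F\|_{\mathcal Y}\le C/R'+o(1)\le\tfrac12 .$$
The map $F\mapsto k$ is linear, and a Neumann series finishes the proof.
\end{proof}

\subsection{Proofs of Theorem \ref{exist} and Corollary \ref{sym}}

Write $\E(g_a+k)=\E(g_a)+\E'k+Q(k)$. On the unit ball of $\mathcal X$, the map $Q$ takes values in $\mathcal Y$ and has Lipschitz constant at most $C\sup w$. By \eqref{small}, Proposition \ref{inverse} and the contraction principle, there is $k$ with $\|k\|_{\mathcal X}\le1$ and $\E(g_a+k)=0$. After the initial time this solution is smooth, and all its scale invariant derivatives are $O(w)$. The curvature of $g_a+k$ is at most $C\ell^{-2}\le C/\vt$.

Let $\Phi_t$ be the flow of $-V(g_a+k)$. Then $g=\Phi_t^*(g_a+k)$ is a Type-I Ricci flow on $M$. In the region $|\sigma|\le1$, the trajectories of $\Phi_t$ satisfy $\sigma'=\sigma/2+O_\gamma$. Follow them backward from $\sigma=0$ at times tending to $T$, and pass to a limit. This produces a point $p$ with $\sigma(\Phi_t(p))=O_\gamma$. So $g$ has a neckpinch at $p$, and $\Phi_t^{-1}$ defines a gauge. Since $w=O_\beta$, this gauge satisfies \eqref{Sbeta}. By Proposition \ref{induct}, the neckpinch has data which agree with $(W,v)$ through order $\Lambda$.

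If $M=\mathbb S^{n+1}$ and the data are invariant under rotations, or also under the reflection, we place the shell around the equator and choose invariant extensions. Every step then preserves the symmetry. This proves Theorem \ref{exist}.

For Corollary \ref{sym}, the coordinates given by arclength from the equator serve as the gauge in Proposition \ref{first}. All later steps commute with $O(n+1)\times\mathbb Z_2$. Hence all gauges are equivariant, and $v=0$ in case 2. In case 1, the coordinate $\sigma$ is rescaled arclength up to the stated error. In case 2, passing to arclength preserves the class of series with polynomial coefficients, and the first term of $u-1$ is $\frac12c_me^{(1-m/2)\tau}H_m$. So $c_m=2C$, and Theorem \ref{exist} determines the pairs $(m,C)$ which occur.

Finally, let $t\to T$ in Theorem \ref{outer}. At $t=T$ we have $\rho^2=W$ and $q=W'/(2\sqrt W)$. Each monomial of $P$ therefore expands in powers of $|x|$ and $\log|x|$. So does the arclength $s=x(1+o(1))$, and inverting this series gives the expansion of $\psi(s,T)^2$. Its first term is $2(n-1)c_ms^m=4(n-1)Cs^m$. \qed

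\end{document}
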